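\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{cite}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\n}{\mathsf{n}}
\newcommand{\lR}{\preccurlyeq}
\DeclareMathOperator{\sign}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

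\begin{document}
\allowdisplaybreaks

\title[Blow-up of small Whitham waves]{Blow-up of small periodic solutions to the Whitham equation with a small smooth source}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35B44, 35Q53, 76B15}
\keywords{Whitham equation, small data, blow-up, normal forms}

\begin{abstract}
We consider the Whitham equation \(u_t+uu_x+Lu=f\) on the circle. We show that initial data of size \(\varepsilon\) in \(H^s\), \(\frac32<s<\frac73\), together with a \(C^\infty\) source of size \(\varepsilon^N\), \(N\) arbitrary, can lead to blow-up of the slope before time \(\varepsilon^{-3}|\log\varepsilon|^{20}\). For any prescribed \(\sigma<\frac23\) the solution remains of size \(\varepsilon\) in \(C^\sigma\) up to the singularity. The proof uses normal-form corrections along particle paths to build an infinite sequence of weakly nonlinear wave trains, each of which compresses the next.
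\end{abstract}
\maketitle

\section{Introduction}
We consider the Whitham equation with a source,
\begin{equation}\label{eq:whitham}
\cN(u):=\partial_tu+u\partial_xu+Lu=f,\qquad u(0)=u_0,
\end{equation}
for real-valued functions on \(\T=\R/2\pi\Z\). With \(D=-\I\partial_x\), the operator
\[
L=\I\sign(D)\sqrt{D\tanh D}
\]
gives the exact linear dispersion of gravity waves on water of unit depth. Its symbol is exponentially close, at high frequencies, to that of
\[
\cL=\I\omega(D),\qquad \omega(\xi)=\sign(\xi)|\xi|^{1/2}.
\]
Replacing \(L\) by \(\cL\) gives, up to a reflection, the fractional Korteweg--de~Vries (fKdV) equation \(u_t+uu_x-|D|^\alpha u_x=f\) with \(\alpha=-\frac12\). Everything below holds for that equation too.

\subsection{Wave breaking}
Whitham \cite{Whitham} proposed his equation as a model that could describe both peaking and breaking, and both are now established for \(f=0\). There is a highest travelling wave, with a \(C^{1/2}\) cusp \cite{EWa}. Solutions whose slope becomes infinite in finite time were obtained by Hur \cite{Hur}, and further proofs and criteria are given in \cite{SW,BNR}. Oh and Pasqualotto \cite{OP} constructed singularities modelled on the self-similar solutions of the Burgers equation, with H\"older exponents \(\frac13,\frac15,\dots\). These breaking results start from data with a large negative slope, so that the dispersion may be treated as a perturbation.

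\subsection{Small solutions}
For small solutions the balance is the opposite one. There are no three-wave resonances between nonzero frequencies, and on the line data of size \(\varepsilon\) in \(H^3\) give solutions that exist for a time \(\gtrsim\varepsilon^{-2}\). This was proved by Ehrnstr\"om and Wang for the fKdV equation \cite{EW1} and for equations of Whitham type \cite{EW2}. Computations indicate that small localised waves disperse \cite{KS}, and the possibility of global small solutions is raised in \cite{SW}. On the circle there is no dispersive decay, and one may ask whether an arbitrarily small disturbance of the state of rest can end in a singularity.

The difficulty is that \(L\) has positive order. A wave of wavenumber \(k\) is weakly nonlinear as long as its slope is small compared with \(k^{1/2}\). A mechanism that produces large slopes from small data therefore does not, by itself, bring the solution within reach of the known breaking criteria. We construct instead a singularity in which every scale stays weakly nonlinear. It requires a source, but the source is smooth up to and including the time of blow-up, and is bounded by any prescribed power of \(\varepsilon\).

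\subsection{Related works}
Maspero and Murgante \cite{MM} showed, for a fractional quasilinear Schr\"odinger equation, that resonant low modes can create a transport field which drives energy to high frequencies. Langella, Maspero, Murgante and Terracina \cite{LMMT} did the same for periodic water waves with constant vorticity. In both works the field is quadratic in the amplitude, and the conclusion is a large but finite growth of high Sobolev norms. In \cite{LMMT} it is asked, for water waves, whether such a cascade can produce a singularity in finite time. We use the same kind of transport. For \eqref{eq:whitham} no two modes have the same frequency, so it first appears at third order.

The plan of adding infinitely many layers, each amplified by the earlier ones, and of placing the errors in a smooth source is that of C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}; see \cite{ABC} for sources that are smooth also in time. Our layers are modulated multiphase waves in the sense of \cite{AB}. As in Grenier \cite{Grenier}, we allow complex amplitudes and put the nonlinear frequency shift in the equation for the phase. To follow the compression we add normal-form corrections to the quantities being estimated and leave the equation as it is, in the manner of the modified energy method \cite{HITW,EW1}.

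We write \(A\lesssim B\) if \(A\le CB\) for a constant \(C\). The \(C^j\) norm of a function is the largest supremum norm of its derivatives of order at most \(j\), taken in all of its variables.

\begin{theorem}\label{thm:main}
Let \(\frac32<s<\frac73\), \(0<\sigma<\frac23\) and \(N\in\mathbb N\). For every sufficiently small \(\varepsilon>0\) there are a time \(T\le\varepsilon^{-3}|\log\varepsilon|^{20}\), a datum \(u_0\) and a source \(f\in C^\infty([0,T]\times\T)\), with
\[
\|u_0\|_{H^s(\T)}+\|u_0\|_{C^s(\T)}\le\varepsilon,\qquad \|f\|_{C^N([0,T]\times\T)}\le\varepsilon^N,
\]
such that the maximal solution \(u\in C([0,T^*);H^s(\T))\) of \eqref{eq:whitham} has \(T^*\le T\) and
\[
\sup_{0\le t<T^*}\|u(t)\|_{C^\sigma(\T)}\le\varepsilon,\qquad \int_0^{T^*}\|\partial_xu(t)\|_{L^\infty}\,\diff t=\infty .
\]
\end{theorem}

The time integral of \(\|f(t)\|_{C^N}\) is at most \(\varepsilon^{N-4}\), so the source cannot simply build up a large wave. When \(\sigma>\frac12\), the solution stays more regular than both the singularities of \cite{OP} and the cusp of the highest wave.

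\begin{remark}
We do not prove the corresponding statement for \(f=0\), or for data that are small in \(H^s\) with \(s\ge\frac73\). Short Whitham waves are modulationally unstable \cite{HJ}, at a rate that is quadratic in the amplitude and hence faster than our cubic compression. The source absorbs the errors which this instability could amplify. The number \(\frac73\) comes from the requirement that each layer contain enough waves for its three components not to separate.
\end{remark}

\subsection{Outline}
In {\bf Section~\ref{sec:wave}} we construct, to any order in the amplitude, a wave with three phases. Two of its frequencies add up to the third, whereas the wavenumbers do not.

In {\bf Section~\ref{sec:modified}} we study the paths \(\dot X=u(t,X)\) in such a wave. A modified phase and a modified Jacobian satisfy simple equations, which show that some paths attract their neighbours at a rate cubic in the amplitude.

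{\bf Section~\ref{sec:step}} is the main part of the paper. Given a flow that compresses by a factor \(\Lambda\) during \([0,T]\), we add a very weak three-phase wave train. The compression shortens and amplifies the train, and the new flow compresses by a factor at least \(\exp(\Lambda^c)\), \(c>0\), \emph{during the same time interval}.

In {\bf Section~\ref{sec:final}} we iterate this step and prove Theorem~\ref{thm:main}.

\section{The three-phase wave}\label{sec:wave}
For \(r>0\) we introduce frequencies and wavenumbers
\[
\mu=(r,1,1+r),\qquad \kappa=(r^2,1,(1+r)^2),
\]
so that \(\mu_j=\omega(\kappa_j)\). With \(m_*=(1,1,-1)\) one has
\[
m_*\cdot\mu=0,\qquad q:=m_*\cdot\kappa=-2r\neq0 .
\]
Let \(e_1,e_2,e_3\) be the standard basis of \(\Z^3\).

\begin{lemma}\label{lemma:nonres}
Let \(r\) be transcendental and \(m\in\Z^3\setminus\{0\}\). Then \(m\cdot\kappa\ne0\). Moreover, \(m\cdot\mu\neq0\) unless \(m\in\Z m_*\), and \(\omega(m\cdot\kappa)\ne m\cdot\mu\) unless \(m=\pm e_j\) for some \(j\).
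\end{lemma}

\begin{proof}
Let \(k=m_1+m_3\) and \(l=m_2+m_3\). Then \(m\cdot\mu=kr+l\) and \(m\cdot\kappa=kr^2+2m_3r+l\), which gives the first two claims. If \(\omega(m\cdot\kappa)=m\cdot\mu\), we may change the sign of \(m\) so that \((m\cdot\mu)^2=m\cdot\kappa\). This forces \(k^2=k\), \(l^2=l\) and \(m_3=kl\), that is, \(m\in\{e_1,e_2,e_3\}\).
\end{proof}

We shall use polynomials in \(\zeta\in\CC^3\) and \(\bar\zeta\). The monomial \(\zeta^k\bar\zeta^l\) is said to have \emph{harmonic} \(k-l\in\Z^3\), and \(F_m\) denotes the part of \(F\) with harmonic \(m\). We write \(\zeta\e^{\I\theta}=(\zeta_j\e^{\I\theta_j})_j\), so that \(F_m(\zeta\e^{\I\theta})=\e^{\I m\cdot\theta}F_m(\zeta)\). The symbol \(\nabla\) stands for the gradient in \(\theta\); thus \(\nabla F_m=\I mF_m\).

\begin{lemma}\label{lemma:profile}
Let \(r\) be transcendental and \(M_0\ge4\). There are real-valued polynomials \(W(p,\zeta)\) and \(\nu_j(p,\zeta)\), \(j=1,2,3\), with coefficients depending smoothly on \(p\) in a neighbourhood of \(\kappa\), such that
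\begin{equation}\label{eq:profile}
\big(\omega(m\cdot p)-m\cdot\nu\big)W_m+\tfrac12(m\cdot p)(W^2)_m=\bigO(|\zeta|^{M_0+1}),\qquad m\in\Z^3 .
\end{equation}
Here \(W_0=0\), \(W_{e_j}=\zeta_j\), and \(W_m=\bigO(|\zeta|^2)\) for \(m\neq\pm e_j\). The \(\nu_j\) are polynomials in \(|\zeta_1|^2,|\zeta_2|^2,|\zeta_3|^2\), with \(\nu_j(p,0)=\omega(p_j)\).
\end{lemma}

\begin{proof}
We solve \eqref{eq:profile} degree by degree, with real coefficients. The terms of degree \(k\) in \(W^2\) involve only terms of lower degree in \(W\). For \(m=0\) the equation is trivial. A monomial with harmonic \(e_j\) is \(\zeta_j\) times a monomial in the \(|\zeta_i|^2\), so for \(m=e_j\) the equation determines the terms of degree \(k-1\) in \(\nu_j\). For \(m\ne0,\pm e_j\) it determines the terms of degree \(k\) in \(W_m\), after division by \(\omega(m\cdot p)-\sum_jm_j\omega(p_j)\). Only finitely many such divisors occur, and by Lemma~\ref{lemma:nonres} they are smooth and nonzero near \(\kappa\). The recursion preserves the relation \(W_{-m}=\overline{W_m}\).
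\end{proof}

We need the first terms at \(p=\kappa\). For \(0<x\le y\) let
\begin{equation}\label{eq:n}
\begin{aligned}
\n_+(x,y)&=\frac{(x^2+y^2)\big(x+y+\sqrt{x^2+y^2}\big)}{2xy},\\
\n_-(x,y)&=-\frac{(x+y)\big(y-x+\sqrt{y^2-x^2}\big)}{2x},
\end{aligned}
\end{equation}
and extend both symmetrically. For \(i\neq j\), the numbers \(\n_\pm(\mu_i,\mu_j)\) are the values of \(m\cdot\kappa/(m\cdot\mu-\omega(m\cdot\kappa))\) at \(m=e_j\pm e_i\). They are therefore the coefficients of \(\zeta_j\zeta_i\) and \(\zeta_j\bar\zeta_i\) in \(W\). The coefficient of \(\zeta_j^2\) is \(\frac12\n_+(\mu_j,\mu_j)\). The equation for \(m=e_j\) then gives
\begin{equation}\label{eq:nu}
\nu_j=\mu_j+\kappa_j\sum_{i}E_{ij}|\zeta_i|^2+\bigO(|\zeta|^4),
\end{equation}
where \(E_{jj}=(1+2^{-1/2})\mu_j\) and \(E_{ij}=(\n_++\n_-)(\mu_i,\mu_j)\) for \(i\ne j\).

\section{The modified phase and Jacobian}\label{sec:modified}
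In this section \(W\) and \(\nu\) are evaluated at \(p=\kappa\). In the wave \(W(\zeta\e^{\I(\kappa x-\nu t)})\), differentiation along a particle path is the operator
\[
\cX=(\kappa W-\nu)\cdot\nabla .
\]
The resonant combination of the phases changes along the path at the rate \(m_*\cdot(\kappa W-\nu)\), and the logarithm of the Jacobian of the flow at the rate \(\kappa\cdot\nabla W\). Both rates are of first order in \(\zeta\). We remove their oscillating parts by adding corrections.

\begin{proposition}\label{prop:drift}
Let \(r\) be a sufficiently small transcendental number. There are real-valued polynomials \(G\) and \(\rho\) vanishing at \(0\), a real form \(H=-\sum_i\beta_i|\zeta_i|^2\), and a monomial \(\Pi=2q\Gamma\zeta_1\zeta_2\bar\zeta_3\), such that
\begin{align}
m_*\cdot(\kappa W-\nu)-q\cX G&=H+\re\Pi+\bigO(|\zeta|^4),\label{eq:phase}\\
\kappa\cdot\nabla W+\cX\log(1+\rho)&=-\im\Pi+\bigO(|\zeta|^4).\label{eq:jacobian}
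\end{align}
There is \(A^*\in\CC^3\) with \(H(A^*)=0\) and \(\Pi(A^*)=\I\). All of this remains true when \(r\) is replaced by any number sufficiently close to it.
\end{proposition}

\begin{proof}
For a polynomial \(G\), put \(\rho=-\kappa\cdot\nabla G\) and
\[
F=W-\cX G=W(1+\rho)+\nu\cdot\nabla G .
\]
By Lemma~\ref{lemma:nonres} we may choose \(G\) of degree at most three, with harmonics outside \(\Z m_*\), so that \(F_m=\bigO(|\zeta|^4)\) for all \(m\notin\Z m_*\). This is done degree by degree, dividing by \(\I m\cdot\mu\). In degrees one and two it gives
\begin{equation}\label{eq:rho}
\rho_m=\frac{m\cdot\kappa}{m\cdot\mu}\,(W+W\rho)_m ,
\end{equation}
so the linear part of \(\rho\) is \(\sum_j\mu_j(\zeta_j+\bar\zeta_j)\). What remains of \(F\) is
\begin{equation}\label{eq:F}
F=2\sum_i\mu_i|\zeta_i|^2+2\Gamma\re(\zeta_1\zeta_2\bar\zeta_3)+\bigO(|\zeta|^4),
\end{equation}
where \(\Gamma\in\R\) is the coefficient of \(\zeta_1\zeta_2\bar\zeta_3\) in \(W+W\rho\).

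The left-hand side of \eqref{eq:phase} equals \(qF-m_*\cdot\nu\). Hence \eqref{eq:phase} follows from \eqref{eq:nu} and \eqref{eq:F}, with
\[
\beta_i=r^2(E_{i1}-2\mu_i)+(E_{i2}-2\mu_i)-(1+r)^2(E_{i3}-2\mu_i).
\]
Differentiating \(F\), one finds \(\kappa\cdot\nabla F=(1+\rho)\,\kappa\cdot\nabla W+\cX\rho\). The left-hand side of \eqref{eq:jacobian} is therefore \((1+\rho)^{-1}\kappa\cdot\nabla F\), and \eqref{eq:jacobian} follows from \eqref{eq:F}.

We next let \(r\to0\). By \eqref{eq:n}, \(\n_\pm(r,y)=\pm(y^2/r+y/2)+\bigO(r)\) for \(1\le y\le2\). Thus \(E_{12},E_{13}\to0\), while \(E_{23}\to2+\sqrt2\). It follows that
\[
\beta_2\to-(1+2^{-1/2}),\qquad \beta_3\to1+2^{-1/2}.
\]
To compute \(\Gamma\), let \(\n_1,\n_2,\n_3\) be the coefficients of \(\zeta_2\bar\zeta_3\), \(\zeta_1\bar\zeta_3\), \(\zeta_1\zeta_2\) in \(W\):
\begin{align*}
\n_1&=\n_-(1,1+r)=-\sqrt{2r}-r+\bigO(r^{3/2}),\\
\n_2&=\n_-(r,1+r)=-\tfrac1r-\tfrac52-\tfrac34r+\bigO(r^2),\\
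\n_3&=\n_+(r,1)=\tfrac1r+\tfrac12+\tfrac54r+\bigO(r^2).
\end{align*}
By \eqref{eq:rho}, the corresponding coefficients in \(\rho\) are \(c_l(\n_l+\mu_i+\mu_j)\), where \(\{i,j,l\}=\{1,2,3\}\) and
\[
c_1=2+r,\qquad c_2=1+2r,\qquad c_3=\frac{1+r^2}{1+r}.
\]
By \eqref{eq:profile} with \(m=m_*\), the coefficient of \(\zeta_1\zeta_2\bar\zeta_3\) in \(W\) is \(-\sqrt{2r}\sum_l\n_l\). Consequently,
\begin{align*}
\Gamma&=\sum_l\Big[(\mu_l+c_l-\sqrt{2r})\,\n_l+c_l(\mu_i+\mu_j)\Big]\\
&=(2+2r-\sqrt{2r})(\n_1+\n_2+\n_3)-\frac{2r\n_3}{1+r}+6+8r+6r^2\\
&=(-4-3r)-(2-r)+6+8r+\bigO(r^{3/2})=6r+\bigO(r^{3/2}).
\end{align*}
For small \(r\) we thus have \(\beta_2<0<\beta_3\) and \(\Gamma\ne0\). The form \(H\) then vanishes at a point with three nonzero components. Scaling this point and rotating one of its components gives \(A^*\). We have used only finitely many open conditions on \(r\), which proves the last assertion.
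\end{proof}

From now on \(r\) is fixed as in Proposition~\ref{prop:drift}. We shall apply the proposition to waves with slowly varying parameters, in the following form.

\begin{corollary}\label{cor:lock}
Let \(a(t),\Omega(t)>0\), \(\alpha(t)\in\CC^3\) and \(\theta(t)\in\R^3\) be \(C^1\) functions, with \(a\) small and \(|\alpha-aA^*|\le a\). Put \(\zeta=\alpha\e^{\I\theta}\) and
\begin{gather*}
\gamma=a^3\Omega,\qquad \Psi=m_*\cdot\theta-qG(\zeta),\\
\mathcal E_1=|\dot\theta-\Omega(\kappa W-\nu)(\zeta)|,\qquad \mathcal E_2=|\dot\alpha|+\Omega a|\alpha-aA^*|+\Omega a^4 .
\end{gather*}
Then
\begin{align*}
|\dot\Psi+\gamma\sin\Psi|&\lesssim\mathcal E_1+\mathcal E_2,\\
\Big|\Omega\,\kappa\cdot\nabla W(\zeta)+\frac{\diff}{\diff t}\log(1+\rho(\zeta))+\gamma\cos\Psi\Big|&\lesssim a\mathcal E_1+\mathcal E_2 .
\end{align*}
\end{corollary}

\begin{proof}
For smooth \(g\) one has \(\frac{\diff}{\diff t}g(\zeta)=\Omega\cX g+\bigO(|\dot\alpha|+a\mathcal E_1)\). We apply this to \(G\) and \(\log(1+\rho)\), and use \eqref{eq:phase}--\eqref{eq:jacobian}. It remains to observe that \(H(\zeta)=\bigO(a|\alpha-aA^*|)\), and that
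\(\Pi(\zeta)=\I a^3\e^{\I\Psi}+\bigO(a^2|\alpha-aA^*|+a^4)\).
\end{proof}

\section{The inductive step}\label{sec:step}
Fix \(\delta\in(0,\frac1{20})\) so small that
\begin{equation}\label{eq:delta}
\tfrac73-5\delta-(1+\delta)s>2\delta,\qquad \tfrac43-2\delta-2\sigma>2\delta .
\end{equation}
Let \(T\ge1\). To avoid a loss of derivatives in the induction we use the smoothing operators
\[
(\mathcal S_\tau v)(t,x)=\iint\varrho(t',x')\,v\big((1-\tau/T)t+\tau t',\,x+\tau x'\big)\,\diff t'\diff x',\qquad 0<\tau<1,
\]
where \(\varrho\in C_c^\infty((0,1)^2)\) has unit integral. On \([0,T]\times\T\) they satisfy
\begin{equation}\label{eq:smoothing}
\|\mathcal S_\tau v\|_{C^j}\le K_j\tau^{-j}\|v\|_{C^0},\qquad \|\mathcal S_\tau v-v\|_{C^j}\le K_j\tau\|v\|_{C^{j+1}},
\end{equation}
with constants \(K_j\ge1\) independent of \(T\).

We say that a real function \(U\in C^\infty([0,T]\times\T)\) \emph{compresses with parameters} \((R,\Lambda)\) if \(R\ge\max(2,T)\), if \(\|U\|_{C^j}\le K_jR^{j+1}\) for all \(j\ge0\), and if there is a path \(\dot X=U(t,X)\) whose Jacobian
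\(J(t)=\exp\int_0^t\partial_xU(t',X(t'))\,\diff t'\)
satisfies
\begin{equation}\label{eq:J}
J(t)\le RJ(t')\quad\text{for }0\le t'\le t\le T,\qquad J(T)=\Lambda^{-1}.
\end{equation}
The aim of this section is the following result.

\begin{proposition}\label{prop:step}
For every integer \(P\ge1\) there is \(\eta(P)\in(0,\delta)\), independent of \(T\), with the following property. Let \(U\) compress with parameters \((R,\Lambda)\), where \(R\le\Lambda^{\eta(P)}\), and define \(h\) by \(\Lambda=h^{-1+3\delta}\). Then there is a real \(v\in C^\infty([0,T]\times\T)\) such that:
\begin{itemize}
\item[(i)] \(\|\cN(U+v)-\cN(U)\|_{C^P}\le h^{1/2}\);
\item[(ii)] \(\|v\|_{C^0}\le h\) and \(\|v(0)\|_{H^s}+\|v(0)\|_{C^s}+\sup_t\|v(t)\|_{C^\sigma}\le h^\delta\);
\item[(iii)] \(|v(T,x)-v(T,x')|\ge h^{4/3}\) for some \(x,x'\) with \(|x-x'|\le h^{11/6}\);
\item[(iv)] \(U+v\) compresses with parameters \((R',\Lambda')\), where
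\[
\log R'=h^{-8\delta/5},\qquad \log\Lambda'\ge h^{-9\delta/5}.
\]
\end{itemize}
\end{proposition}

In the proof, \(A\lR B\) means that \(|A|\le R^CB\), with \(C\) depending only on \(r\), \(\delta\) and \(P\). The number of derivatives and harmonics that we use is also bounded in terms of these parameters. Since \(2\le R\le h^{-\eta}\), a bound \(A\lR h^c\) implies \(|A|\le h^{c'}\) for any fixed \(c'<c\), once \(\eta\) is small. We use this finitely many times, and choose \(\eta\) last.

\subsection{The scales}
We introduce the length of the new wave train, its frequency and its relative amplitude,
\[
\lambda(t)=h^\delta J(t),\qquad \Omega(t)=(h\lambda(t))^{-1/2},\qquad a(t)=h^{\frac13-\delta}\Big(\frac{\Omega(t)}{\Omega(T)}\Big)^3 .
\]
The train will contain about \(h^{-1}\) waves, of wavenumber about \(\Omega^2\) and height about \(a/\Omega\). Note that \(\lambda a/\Omega\) is constant in time. At the endpoints,
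\begin{equation}\label{eq:endpoints}
\begin{gathered}
\lambda(T)=h^{1-2\delta},\qquad \Omega(T)=h^{-1+\delta},\qquad (a/\Omega)(T)=h^{\frac43-2\delta},\\
\Omega(0)^2=h^{-1-\delta},\qquad (a/\Omega)(0)=h^{\frac73-5\delta}.
\end{gathered}
\end{equation}
By \eqref{eq:J} we have \(\lambda(T)\lR\lambda(t)\lR h^\delta\), and hence on all of \([0,T]\)
\begin{equation}\label{eq:small}
h\lR\lambda\lR h^\delta,\quad \Omega^{-1}\lR h^{\frac12},\quad h\Omega\lR h^\delta,\quad a\lR h^{\frac13-\delta},\quad a^2\lambda^{-\frac12}\lR h^{\frac16-\delta}.
\end{equation}
In particular \(a\le h^{1/4}\). The time derivatives of \(\log\lambda\), \(\log\Omega\) and \(\log a\) are \(\lR1\).

Let \(y=x-X(t)\) and \(z=y/\lambda\), and write
\[
U=\dot X+\dot\lambda z+\lambda\widetilde U,\qquad
\widetilde U(t,z)=\lambda z^2\int_0^1(1-\xi)\,\partial_x^2U(t,X+\xi\lambda z)\,\diff\xi .
\]
With \(\langle z\rangle=(1+z^2)^{1/2}\), one then has
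\begin{equation}\label{eq:Utilde}
\partial_t^i\partial_z^l\widetilde U\lR\lambda\langle z\rangle^{2-l}\qquad\text{when }\lambda\langle z\rangle\le1 .
\end{equation}
In the variables \((t,z)\) the expression \(\partial_tv+\partial_x(Uv)\) becomes \(\partial_tv+(\dot\lambda/\lambda)v+\partial_z(\widetilde Uv)\), and \(\cL_x=\lambda^{-1/2}\cL_z\).

Fix \(\chi\in C_c^\infty((-2,2);[0,1])\) with \(\chi=1\) on \([-1,1]\), and set
\[
M=4P+6,\qquad \ell=h^{\delta/(4P+4)},\qquad \chi_\ell(t,z)=\chi(\lambda z/\ell).
\]
We take \(W\) and \(\nu\) from Lemma~\ref{lemma:profile} with \(M_0=4M\).

\subsection{The dispersive operator}
We record three standard facts. On \(\R\), the operator \(\cL\) is principal-value convolution with a multiple of \(\sign(y)|y|^{-3/2}\), so \(\|\cL g\|_{C^0}\lesssim\|g\|_{C^1}\). The periodic kernel of \(L\) differs from the periodisation of this kernel by a smooth function. Hence, if \(g\) is supported in \([-1,1]\) and is regarded also as a function on \(\T\),
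\begin{equation}\label{eq:periodic}
Lg=\cL g+k_0*g\qquad\text{on }[-\pi,\pi],
\end{equation}
where \(k_0\) is a fixed smooth function on \((-2\pi,2\pi)\).

Next, \(\cL^{-1}\) is convolution with a multiple of \(\sign(z)|z|^{-1/2}\), and
\begin{equation}\label{eq:inverse}
\max_{l\le j}\,\sup_z\,\langle z\rangle^{\frac14+l}|\partial_z^l\cL^{-1}g|\lesssim\max_{l\le j}\,\sup_z\,\langle z\rangle^{\frac34+l}|\partial_z^lg| .
\end{equation}
To see this, cut \(g\) smoothly at a distance comparable to \(\langle z\rangle/4\) from \(z\). Let the derivatives fall on \(g\) in the near part and on the kernel in the far part. In the same way, if \(g\) is smooth and supported in \([-2,2]\), then \(\partial_z^l|D|^{1/2}g=\partial_z^{l+1}\cL^{-1}g=\bigO(\langle z\rangle^{-3/2-l})\).

Finally, let \(\psi\) be real and smooth on \([-3,3]\) with \(|\psi'|\ge c>0\), and let \(b\) be smooth and supported in \([-2,2]\). Then, uniformly on \(\R\),
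\begin{equation}\label{eq:wkb}
h^{1/2}\cL(\e^{\I\psi/h}b)=\e^{\I\psi/h}\big(\I\omega(\psi')b+hQ[\psi]b\big)+\bigO(h^M),
\end{equation}
where
\[
hQ[\psi]b(z)=\sum_{k=1}^{2M}\frac{\I\,\omega^{(k)}(\psi'(z))}{k!}(hD_{z'})^k\Big[\e^{\I(\psi(z')-\psi(z)-\psi'(z)(z'-z))/h}\,b(z')\Big]_{z'=z}.
\]
The constant depends on \(c\) and on finitely many derivatives of \(\psi\) and \(b\). This is the fundamental asymptotic expansion lemma \cite[Chapter VIII]{Taylor}. The singularity of \(\omega\) at the origin is harmless, since the Fourier transform of \(\e^{\I\psi/h}b\) is smaller than any power of \(h\) for \(|h\xi|\le c/2\). Note that \(Q[\psi]b\) is a polynomial in \(h\), and that each of its terms contains a derivative of \(\psi'\) or of \(b\) as a factor.

\subsection{The modulation equations}
We look for a wave train accompanied by a mean flow,
\begin{equation}\label{eq:ansatz}
v^\flat=h\lambda w+\frac a\Omega\sum_{m\ne0}V_m\e^{\I m\cdot\varphi/h},\qquad V_m=\frac1aW_m(p,aA)+\frac1\Omega Z_m,\qquad p=\partial_z\varphi .
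\end{equation}
The unknown is \(Y=(\varphi,A,Z,w)\), a collection of functions of \((t,z)\). The phase \(\varphi\in\R^3\) is defined for \(|z|\le3\). The amplitudes \(A\in\CC^3\) and \(Z_m=\overline{Z_{-m}}\) are supported in \(|z|\le2\). Only finitely many \(Z_m\) are nonzero, and \(Z_0=Z_{\pm e_j}=0\), so that \(V_0=0\) and \(V_{e_j}=A_j\). The mean flow \(w\) is real and supported in \(\lambda|z|\le2\ell\). Products such as \((V^2)_m\) are convolutions in \(m\). We abbreviate
\[
B=\widetilde U+hw,\qquad W=W(p,aA),\qquad \nu=\nu(p,aA),\qquad d_m=\omega(m\cdot p)-m\cdot\nu .
\]

Insert \eqref{eq:ansatz} in \(\cN(U+v^\flat)-\cN(U)\), with \(\cL\) in place of \(L\). The non-oscillating terms add up to
\begin{equation}\label{eq:mean}
g_0=h\lambda^{1/2}\cL_z(w+\cK),
\end{equation}
where
\[
\cK=\lambda^{\frac12}\cL_z^{-1}\Big(\partial_tw+2\frac{\dot\lambda}\lambda w+\partial_z(\widetilde Uw)+hw\partial_zw\Big)+\frac{a^2}{2\lambda^{1/2}}|D_z|^{\frac12}(V^2)_0 .
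\]
By \eqref{eq:wkb}, and because \(\lambda a/\Omega\) is constant, the coefficient of \(\e^{\I m\cdot\varphi/h}\) is
\begin{multline}\label{eq:mode}
\frac a\Omega\Big(\partial_tV_m+\partial_z(BV_m)+\frac\I h\,m\cdot(\partial_t\varphi+Bp)V_m\Big)\\
+a\big(\I\omega(m\cdot p)+hQ[m\cdot\varphi]\big)V_m+\frac{a^2}2(\I m\cdot p+h\partial_z)(V^2)_m,
\end{multline}
up to a total error \(\bigO(h^M)\). Suppose that
\begin{equation}\label{eq:eikonal}
\partial_t\varphi+Bp+h\Omega\nu=0 .
\end{equation}
Using \eqref{eq:profile} and \(a^{M_0}\le h^M\), we may then write \eqref{eq:mode} as
\begin{equation}\label{eq:mode2}
\frac a\Omega\big(\partial_tV_m+\I d_mZ_m+S_m\big)+\bigO(h^M),
\end{equation}
with
\[
S_m=\partial_z(BV_m)+h\Omega\Big(Q[m\cdot\varphi]V_m+\frac a2\partial_z(V^2)_m\Big)+\frac\I2(m\cdot p)\big(Z(W+aV)\big)_m .
\]

We prescribe \(\varphi\) and \(A\) at the \emph{final} time. This leads to the map \(\cT Y=(\varphi^\sharp,A^\sharp,Z^\sharp,w^\sharp)\) given by
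\begin{equation}\label{eq:map}
\begin{aligned}
\varphi^\sharp&=\kappa z+\int_t^T(Bp+h\Omega\nu)\,\diff t', & A_j^\sharp&=\chi A_j^*+\int_t^TS_{e_j}\,\diff t',\\
Z_m^\sharp&=\I d_m^{-1}(\partial_tV_m+S_m)\quad(m\ne0,\pm e_j), & w^\sharp&=-\chi_\ell\,\cK .
\end{aligned}
\end{equation}
It preserves the conditions on supports and reality. It loses derivatives and enlarges the set of harmonics, but we shall iterate it only a bounded number of times. Let \(Y^0=(\kappa z,\chi A^*,0,0)\), and let
\[
\|Y\|_j=\|\varphi\|_{C^j}+\|A\|_{C^j}+\sum_m\|Z_m\|_{C^j}+\max_{i+l\le j}\,\sup_{t,z}\,\langle z\rangle^{\frac34+l}|\partial_t^i\partial_z^lw| .
\]

\begin{lemma}\label{lemma:iteration}
Fix \(j_0\) depending only on \(P\), and let \(\vartheta=\ell^{1/4}\). There is \(k_*=k_*(\delta,P)\) such that, for small \(\eta\), the iterate \(Y=\cT^{k_*}Y^0\) is well defined and satisfies
\begin{equation}\label{eq:approx}
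\|Y-Y^0\|_{j_0}\le2\vartheta,\qquad \|\cT Y-Y\|_{j_0}\le h^{M+10}.
\end{equation}
Moreover, for \(|z|\le1\),
\begin{equation}\label{eq:plateau}
p-\kappa\lR\lambda(t),\qquad A-A^*\lR\lambda(t)+h^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Choose \(k_*\) so that \(\vartheta^{k_*}\le h^{M+10}\). The first \(k_*+1\) iterates involve a fixed finite set of harmonics. As long as \(p-\kappa=\bigO(\vartheta)\), Lemma~\ref{lemma:nonres} shows that the corresponding quantities \(m\cdot p\) for \(m\neq0\), and \(d_m\) for \(m\ne0,\pm e_j\), stay away from zero.

Consider the two integrands in \eqref{eq:map} and the expression for \(Z_m^\sharp\). Each of their terms is a smooth function of finitely many derivatives of \(Y\), multiplied by at least one of
\[
\widetilde U,\quad h,\quad h\Omega,\quad a,\quad \Omega^{-1},
\]
or by a derivative of one of these. Here we use that \(W=\bigO(a)\), and that \(W_m=\bigO(a^2)\) for \(m\ne\pm e_j\). By \eqref{eq:small} and \eqref{eq:Utilde} these factors are \(\lR h^\delta\) for \(|z|\le3\), together with their derivatives. Integration in time costs a factor \(T\le R\).

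In \(w^\sharp\), the argument of \(\cL_z^{-1}\) obeys the same weighted bounds as \(w\), up to a factor \(\lR1\) and the loss of one derivative; this follows from \eqref{eq:Utilde}. By \eqref{eq:inverse}, the first term of \(\cK\) then gains the factor \((\lambda\langle z\rangle)^{1/2}\), which is \(\lesssim\ell^{1/2}\) on the support of \(\chi_\ell\). The second term carries the factor \(a^2\lambda^{-1/2}\lR h^\delta\). Also \(\partial_t^i\partial_z^l\chi_\ell\lR\langle z\rangle^{-l}\).

There is therefore \(j_1=j_1(P)\) such that, for \(j\) in any fixed finite range and \(\eta\) small,
\[
\|\cT Y^0-Y^0\|_j\le\vartheta,\qquad \|\cT Y-\cT Y'\|_j\le\vartheta\|Y-Y'\|_{j+j_1},
\]
whenever \(Y\) and \(Y'\) lie within \(2\vartheta\) of \(Y^0\) in \(\|\cdot\|_{j+j_1}\). By induction,
\[
\|\cT^{k+1}Y^0-\cT^kY^0\|_{j_0+(k_*-k)j_1}\le\vartheta^{k+1},\qquad 0\le k\le k_*,
\]
and \eqref{eq:approx} follows.

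For \eqref{eq:plateau}, we claim that every iterate satisfies
\begin{equation}\label{eq:claim}
p-\kappa,\ \partial_zA,\ \partial_zZ\lR\lambda(t),\qquad Z\lR\lambda(t)+h^{1/4}\qquad\text{for }|z|\le1,
\end{equation}
and that the same bounds hold for the derivatives of these functions. This is clear for \(Y^0\). Assume it for one iterate. On \(|z|\le1\), the function \(B\) and its derivatives are \(\lR\lambda\), because \(h\lR\lambda\). By the chain rule, the \(z\)-derivatives of \(Bp+h\Omega\nu\), \(S_m\), \(V_m\) and \(d_m\) are then \(\lR\lambda\). Since \eqref{eq:J} gives
\[
\int_t^T\lambda(t')\,\diff t'\le R^2\lambda(t),
\]
the first group of bounds in \eqref{eq:claim} holds for the next iterate.

Furthermore, all terms in \(S_m\) but the last contain \(B\) or a \(z\)-derivative of \(B\), \(p\), \(A\) or \(Z\). The last term is \(\lR a\sum_{m'}|Z_{m'}|\). Thus \(S_m\lR\lambda+h^{1/2}\), and similarly \(\partial_tV_m\lR\lambda+h^{1/4}\) for \(m\ne\pm e_j\), with the same bounds for derivatives. This proves the remaining bound in \eqref{eq:claim}. Integrating \(S_{e_j}\) gives the bound on \(A-A^*\).
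\end{proof}

We fix \(j_0\) large enough for \eqref{eq:wkb} and for the differentiations below. With \(Y\) from Lemma~\ref{lemma:iteration} and \(v^\flat\) from \eqref{eq:ansatz}, regarded as a function on \([0,T]\times\T\), we define
\[
v=\mathcal S_\tau v^\flat,\qquad \tau=h^{4P+20}.
\]
Each derivative of \(v^\flat\) in \((t,x)\) costs a factor \(\lR\Omega^2\lR h^{-2}\). Hence \(\|v^\flat\|_{C^j}\lR h^{-2j}\), and \eqref{eq:smoothing} gives
\begin{equation}\label{eq:close}
\|v-v^\flat\|_{C^{P+3}}\lR h^{2P+12}.
\end{equation}

\subsection{The residual and the size of the layer}
\begin{proof}[Proof of Proposition~\ref{prop:step}\,(i)]
Let \(g=\cN(U+v^\flat)-\cN(U)\), so that \(\|g\|_{C^{2P}}\lR h^{-4P-2}\). Write
\[
g=g_0+k_0*(h\lambda w)+g_1,
\]
with \(g_0\) as in \eqref{eq:mean} and \(k_0\) as in \eqref{eq:periodic}. All estimates are made for \(|y|\le\pi\).

By \eqref{eq:approx}, both the left-hand side of \eqref{eq:eikonal} and the bracket in \eqref{eq:mode2} are \(\bigO(h^{M+10})\). The convolution of \(k_0\) with the oscillating part of \(v^\flat\) is \(\lR h^M\), by non-stationary phase. Therefore \(\|g_1\|_{C^0}\lR h^M\).

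For the mean part we have
\[
g_0=h\lambda\,\cL_y\big((1-\chi_\ell)\cK+(w-w^\sharp)\big).
\]
The function \((1-\chi_\ell)\cK\) is supported in \(|y|\ge\ell\). By the weighted bounds on \(\cK\), its derivatives of order \(j\) in \((t,x)\) are \(\lR\ell^{-j}\). Those of \(w-w^\sharp\) are \(\lR h^{M+10-j}\). Thus
\[
\|g_0\|_{C^{2P}}+\|k_0*(h\lambda w)\|_{C^{2P}}\lR h\ell^{-2P-1}\le h^{1-\delta}.
\]
It follows that \(\|g_1\|_{C^{2P}}\lR h^{-4P-2}\), and by interpolation \(\|g_1\|_{C^P}\lR h^{M/2-2P-1}=h^2\). Hence \(\|g\|_{C^P}\lR h^{1-\delta}\). By \eqref{eq:close}, replacing \(v^\flat\) with \(v\) changes \(g\) by \(\lR h^{10}\) in \(C^P\).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}\,(ii) and (iii)]
By \eqref{eq:close} it suffices to consider \(v^\flat\). The mean flow \(h\lambda w\) is \(\lR h^{1+\delta}\), and its \(x\)-derivative is \(\lR h\). At \(t=0\), where \(\lambda=h^\delta\), its \(C^3(\T)\) norm is \(\lR h^{1-2\delta}\).

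The oscillating part has \(C^j(\T)\) norm \(\lR(a/\Omega)\Omega^{2j}\) at time \(t\). We interpolate and use \eqref{eq:J} and \eqref{eq:endpoints}. Its norms in \(C^0\) and \(C^\sigma\) are at all times \(\lR h^{\frac43-2\delta}\) and \(\lR h^{\frac43-2\delta-2\sigma}\), respectively. Its norms in \(H^s\) and \(C^s\) at \(t=0\) are \(\lR h^{\frac73-5\delta-(1+\delta)s}\). In view of \eqref{eq:delta}, this proves (ii).

At \(t=T\) and for \(|z|\le1\) the oscillating part equals
\[
h^{\frac43-2\delta}\Big(2\re\sum_jA_j^*\e^{\I\kappa_jz/h}+\bigO(h^{1/4})\Big).
\]
The sum is a fixed non-constant function of \(z/h=y/h^{2-2\delta}\). So there are two points at distance \(\lesssim h^{2-2\delta}\) at which the values differ by \(\gtrsim h^{\frac43-2\delta}\). The mean flow changes by \(\lR h^{3-2\delta}\) between them, and (iii) follows.
\end{proof}

\subsection{The new compression}
\begin{proof}[Proof of Proposition~\ref{prop:step}\,(iv)]
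Let \(R'=\exp(h^{-8\delta/5})\). By \eqref{eq:smoothing},
\[
\|U+v\|_{C^j}\le K_j(R^{j+1}+\tau^{-j})\le K_j(R')^{j+1}\qquad\text{for all }j\ge0.
\]
It remains to find the path. In the variable \(z\), a path \(X'\) of \(U+v\) satisfies
\begin{equation}\label{eq:path}
\dot z=B+h\Omega a\sum_mV_m\e^{\I m\cdot\varphi/h}+\bigO(h^9).
\end{equation}
The right-hand side is \(\lR h^\delta\) for \(|z|\le1\). A path that meets \(|z|\le\frac12\) therefore stays in \(|z|\le1\) throughout \([0,T]\). Along such a path we apply Corollary~\ref{cor:lock} with
\[
\theta(t)=\varphi(t,z(t))/h,\qquad \alpha(t)=a(t)A(t,z(t)).
\]
From \eqref{eq:eikonal}, which holds up to \(\bigO(h^{M+10})\), and from \eqref{eq:plateau} and \eqref{eq:path}, we obtain
\[
\mathcal E_1\lR1+\Omega\lambda,\qquad \mathcal E_2\lR1+\Omega a^2(\lambda+h^{1/2})+\Omega a^4 .
\]
Similarly, differentiating \eqref{eq:ansatz} and using \eqref{eq:plateau},
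\[
\partial_x(U+v)(t,X')-\partial_xU(t,X)-\Omega\,\kappa\cdot\nabla W(\kappa,\zeta)\lR1+a\Omega\lambda .
\]
The quantities \(a\Omega\lambda\), \(\Omega a^2h^{1/2}\) and \(\Omega a^4\) are constant multiples of positive powers of \(\Omega\). They are therefore \(\lR\) their values at \(T\), which are \(h^{\frac13-2\delta}\), \(h^{\frac16-\delta}\) and \(h^{\frac13-3\delta}\). If \(J'\) is the Jacobian along \(X'\), Corollary~\ref{cor:lock} now gives
\begin{align}
\dot\Psi+\gamma\sin\Psi&\lR1+\Omega\lambda,\label{eq:Psi}\\
\frac{\diff}{\diff t}\log\frac{(1+\rho(\zeta))J'}{J}+\gamma\cos\Psi&\lR1,\label{eq:J'}
\end{align}
where
\[
\gamma=a^3\Omega=h^{-2\delta}\big(\Omega/\Omega(T)\big)^{10}.
\]

Let \(t_0\) be the first time at which \(\Omega=h^{\delta/20}\Omega(T)\). It lies in \((0,T)\) by \eqref{eq:endpoints}. For \(t\le t_0\) we have \(\gamma\le h^{-3\delta/2}\). For \(t\ge t_0\), \eqref{eq:J} gives \(\Omega(t)\ge R^{-1/2}\Omega(t_0)\), so that
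\[
\gamma\ge R^{-5}h^{-3\delta/2},\qquad \Omega\lambda=(h\Omega)^{-1}\le R^{1/2}h^{-21\delta/20}.
\]
Thus \eqref{eq:Psi} yields \(|\dot\Psi+\gamma\sin\Psi|\le\gamma/2\) on \([t_0,T]\).

As \(z(t_0)\) runs through \([-\frac12,\frac12]\), the value \(\Psi(t_0)\) varies continuously over an interval of length \(\gtrsim h^{-1}\), because \(q\neq0\). We choose the path so that \(\Psi(t_0)\in2\pi\Z\). The last inequality then prevents \(|\Psi(t)-\Psi(t_0)|\) from reaching \(\pi/3\), and so \(\cos\Psi\ge\frac12\) on \([t_0,T]\). Integrating \eqref{eq:J'}, we find for \(t'\le t\) that
\[
\log\frac{J'(t)}{J'(t')}\le\log R+Th^{-3\delta/2}+R^C\le h^{-8\delta/5}=\log R' .
\]
Finally, \(\dot\gamma/\gamma\lR1\). Hence \(\gamma\ge\frac12h^{-2\delta}\) on an interval of length \(R^{-C}\) ending at \(T\), and this interval lies in \([t_0,T]\). For \(\Lambda'=1/J'(T)\) we conclude that
\[
\log\Lambda'\ge\tfrac14R^{-C}h^{-2\delta}-Th^{-3\delta/2}-R^C\ge h^{-9\delta/5}. \qedhere
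\]
\end{proof}

\section{Proof of the main result}\label{sec:final}
We use the classical local theory \cite{Kato,KP}, which applies because \(L\) is skew-adjoint on every Sobolev space. If \(s>\frac32\), \(u_0\in H^s(\T)\) and \(f\in C^\infty([0,T]\times\T)\), then \eqref{eq:whitham} has a unique maximal solution, continuous in time with values in \(H^s\). Either it exists on \([0,T]\), or it exists on \([0,T^*)\) for some \(T^*\le T\), and \(\int_0^{T^*}\|\partial_xu\|_{L^\infty}\,\diff t=\infty\).

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{The first layer.} Apply Lemma~\ref{lemma:profile} with \(M_0=N+4\). For this layer only, replace \(r\) by a nearby rational number. We take it so close that \(W\) and \(\nu\) are defined at the new \(\kappa\), that \(m\cdot\kappa\neq0\) for all harmonics of \(W\), and that Proposition~\ref{prop:drift} applies. Let \(\Omega\) be an integer multiple of its denominator with \(|\log\varepsilon|\le\Omega\le2|\log\varepsilon|\). Put
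\[
a=\varepsilon|\log\varepsilon|^{-6},\qquad T=\Omega a^{-3}\le\varepsilon^{-3}|\log\varepsilon|^{20},
\]
and
\[
U_0=\Omega^{-1}W(\kappa,aA^*\e^{\I\theta}),\qquad \theta=\Omega^2\kappa x-\Omega\,\nu(\kappa,aA^*)\,t .
\]
Since \(\Omega^2\kappa\in\Z^3\), this is a trigonometric polynomial on \(\T\), and
\begin{equation}\label{eq:first}
\begin{aligned}
\sup_t\|U_0(t)\|_{C^3}&\lesssim a\Omega^5=o(\varepsilon),\\
\|\cN(U_0)\|_{C^N}&\lesssim\Omega^{2N}\big(a^{N+5}+\e^{-c\Omega^2}\big)=o(\varepsilon^N).
\end{aligned}
\end{equation}
The two terms in the second line come from \eqref{eq:profile} and from the difference between \(L\) and \(\cL\).

Along a path of \(U_0\), Corollary~\ref{cor:lock} applies with \(\alpha=aA^*\), \(\mathcal E_1=0\) and \(\mathcal E_2=a\gamma\). Moreover \(\partial_xU_0=\Omega\,\kappa\cdot\nabla W\). Choose the path with \(\Psi(0)=0\). Then \(|\Psi|\le\pi/3\) for all \(t\ge0\), and
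\[
\log J(t)-\log J(t')\le1-\tfrac13\gamma(t-t'),\qquad t'\le t .
\]
We have \(\gamma T=\Omega^2\), and the frequencies of \(U_0\) in \((t,x)\) are \(\lesssim\Omega^2\). Thus \(U_0\) compresses with parameters
\[
R_0=a^{-4},\qquad \Lambda_0\ge\exp\big(\tfrac13|\log\varepsilon|^2-1\big).
\]
In particular \(\log R_0/\log\Lambda_0\to0\) as \(\varepsilon\to0\).

\emph{The iteration.} Suppose that \(U_n\) compresses with parameters \((R_n,\Lambda_n)\), and that \(R_n\le\Lambda_n^{\eta(N)}\). Let \(P_n\) be the largest integer \(P\in[N,N+n]\) with \(R_n\le\Lambda_n^{\eta(P)}\). Proposition~\ref{prop:step} with \(P=P_n\) gives a number \(h_n\le\Lambda_n^{-1}\) and a layer \(v_n\), and we set \(U_{n+1}=U_n+v_n\). By part (iv),
\[
\frac{\log R_{n+1}}{\log\Lambda_{n+1}}\le h_n^{\delta/5},\qquad h_{n+1}\le\exp\big(-h_n^{-9\delta/5}\big).
\]
If \(\varepsilon\) is small, the construction therefore continues indefinitely, with \(h_{n+1}\le h_n^2\) and \(P_n\to\infty\). Note that \(h_0\) is smaller than any power of \(\varepsilon\) as \(\varepsilon\to0\).

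By part (i), \(\cN(U_n)\) converges in \(C^P([0,T]\times\T)\) for every \(P\). Its limit \(f\) is smooth, and \(\|f\|_{C^N}\le\varepsilon^N\) by \eqref{eq:first}. By part (ii), \(U_n\) converges uniformly to a function \(U\) with \(\sup_t\|U(t)\|_{C^\sigma}\le\varepsilon\). Also by (ii), \(U_n(0)\) converges in \(H^s\cap C^s\) to a datum \(u_0\) with \(\|u_0\|_{H^s}+\|u_0\|_{C^s}\le\varepsilon\).

At the points \(x,x'\) given by part (iii) for \(v_n\) we have \(|x-x'|\le h_n^{11/6}\) and
\[
|U(T,x)-U(T,x')|\ge h_n^{4/3}-K_1R_n^2h_n^{11/6}-2\sum_{k>n}h_k\ge\tfrac12h_n^{4/3}.
\]
Hence \(U(T)\) is not Lipschitz continuous.

\emph{The singularity.} Let \(u\) be the maximal \(H^s\) solution of \eqref{eq:whitham} with this datum and this source. On any compact interval of existence \(\partial_xu\) is bounded, and
\[
\frac{\diff}{\diff t}\|u-U_n\|_{L^2}^2=-\int_\T\partial_xu\,(u-U_n)^2\,\diff x+2\int_\T\big(f-\cN(U_n)\big)(u-U_n)\,\diff x .
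\]
Gr\"onwall's inequality gives \(U_n\to u\) in \(L^2\), so \(u=U\) as long as \(u\) exists. In particular \(\|u(t)\|_{C^\sigma}\le\varepsilon\). Since \(H^s(\T)\subset C^1(\T)\) and \(U(T)\) is not Lipschitz continuous, \(u\) does not exist on all of \([0,T]\). The local theory now gives \(T^*\le T\) and \(\int_0^{T^*}\|\partial_xu\|_{L^\infty}\,\diff t=\infty\).
\end{proof}

\end{document}
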